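\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Re}{\operatorname{Re}}

\title{One-dimensional driven diffusion at an inflection point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a conserved density in one dimension, driven by a cubic current
and by conservative noise, with a fixed ultraviolet cutoff. When the mean
density is tuned to the inflection point of the current, the
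Kardar--Parisi--Zhang nonlinearity cancels and the remaining cubic term is
marginal. It has been predicted since the early 1990s that the diffusivity
then grows like $(\log t)^{1/2}$. For every nonzero coupling $g$, we prove
that the diffusivity is asymptotic to $|g|(\sqrt3\,\pi^{-1}\log t)^{1/2}$,
and that the density has a Gaussian limit on the corresponding superdiffusive
scale. The proof is a renormalisation group analysis of the generator,
modelled on the analysis of the tricritical point of the three-dimensional
$|\varphi|^6$ model.
\end{abstract}

\section{Introduction and main results}

The large-scale fluctuations of a driven system with one conserved quantity
are governed by the relation between its current and its density. In one
dimension, a current with nonzero curvature places the system in the
Kardar--Parisi--Zhang (KPZ) class, where the diffusivity grows like
$t^{1/3}$. At an inflection point the curvature vanishes, and a different
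behaviour appears. This case arose in the study of the interface of the Toom
model \cite{DLSS91}. Simulations and non-rigorous calculations
\cite{DS92,PBMH92,BPB94} led to the prediction that the fluctuations are
Gaussian and that the diffusivity grows like $(\log t)^{1/2}$.

In this paper, we prove this prediction for the stochastic Burgers equation
with cubic current, and we compute the constant. The best previous bounds
known to us in this universality class are due to Quastel and Valk\'o
\cite{QV13}. They concern lattice gases, and place the diffusivity between
multiples of $\log\log t$ and $\log t$, in the sense of Laplace transforms.

Our starting point is that an inflection point is a dynamical counterpart of
a tricritical point. Bauerschmidt, Lohmann and Slade \cite{BLS20} constructed
the tricritical point of the $|\varphi|^6$ model on $\Z^3$ by tuning two
relevant parameters. The coupling that survives the tuning is marginal, and
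the renormalisation group (RG) drives it to zero. We use the same strategy,
with the mean density and the velocity of the frame as the tuned parameters.

\subsection{Cubic Burgers equation}

On the circle $\R/L\Z$, let $\Pi$ be the projection onto Fourier modes with
$|k|\le1$. Given $\nu>0$, a space-time white noise $\xi$, and a polynomial
$j(\varrho)=g\varrho^3+b\varrho^2+c\varrho$ with $g\ne0$, we consider
\begin{equation}\label{e:spde}
 \partial_t\varrho+\partial_x\Pi j(\varrho)
 =\nu\partial_x^2\varrho+\sqrt{2\nu}\,\partial_x\Pi\xi,
 \qquad \varrho=\Pi\varrho .
\end{equation}
This is a finite-dimensional diffusion, and it conserves the spatial mean
$\bar\varrho$. Let $\K=\{k\in\frac{2\pi}{L}\Z:0<|k|\le1\}$, and write
\[
 \varrho=\bar\varrho+u,\qquad u(x)=L^{-1/2}\sum_{k\in\K}u_ke^{ikx}.
\]
The law under which $u_k=\bar u_{-k}$, $k>0$, are independent standard
complex Gaussian variables is invariant. We always start from this law.
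The \emph{diffusivity} is defined by the Green--Kubo formula
\begin{equation}\label{e:GK}
 \mathsf D_L(t)=\nu+\frac1{2tL}
 \operatorname{Var}\Big(\int_0^t\!\!\int_0^L j(\varrho(r,x))\,dx\,dr\Big).
\end{equation}

\subsection{Tuning to the inflection point}

Let $\gamma=\E u(x)^2$ and $\wick{u^3}=u^3-3\gamma u$. Then
\[
 j(\bar\varrho+u)=j(\bar\varrho)+(j'(\bar\varrho)+3g\gamma)u
 +(3g\bar\varrho+b)u^2+g\,\wick{u^3}.
\]
The linear and quadratic terms are both relevant in the RG sense. We remove
them by choosing the density $\bar\varrho$ and the velocity $v$ of the frame as
\begin{equation}\label{e:tune}
 \bar\varrho=-\frac b{3g},\qquad v=j'(\bar\varrho)+3g\gamma .
\end{equation}
From now on, $u(t,x)=\varrho(t,x+vt)-\bar\varrho$. This field solves
\eqref{e:spde} with current $g\,\wick{u^3}$.

\subsection{Main results}

Let
\begin{equation}
 \beta=\frac{\sqrt3}{2\pi},\qquad \mathsf D_*(t)=|g|\sqrt{2\beta\log t}.
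\end{equation}
Neither theorem has a smallness hypothesis, and neither limit depends on $\nu$.

\begin{theorem}\label{thm:D}
Let $\nu>0$ and $g\neq0$, and assume \eqref{e:tune}. As $t\to\infty$,
uniformly in $L\ge t^2$,
\[
 \mathsf D_L(t)=(1+o(1))\,\mathsf D_*(t).
\]
\end{theorem}

For the second theorem, we extend $u$ periodically and set
$x_T=(T\mathsf D_*(T))^{1/2}$. For a real Schwartz function $\varphi$, let
\[
 u^T(t,\varphi)=x_T^{-1/2}\int_\R u(Tt,x)\varphi(x/x_T)\,dx .
\]

\begin{theorem}\label{thm:clt}
Let $\nu>0$ and $g\neq0$, and assume \eqref{e:tune}. As $T\to\infty$ with
$L\ge T^2$, the finite-dimensional distributions of $u^T$ converge to those
of the centred Gaussian process $w$ with
\[
 \E\, w(t,\varphi)w(t',\varphi')
 =\int_\R e^{-|t-t'|k^2}\hat\varphi(k)\overline{\hat\varphi'(k)}\,\frac{dk}{2\pi}.
\]
\end{theorem}

The limit is the stationary solution of the linear equation
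$\partial_tw=\partial_x^2w+\sqrt2\,\partial_x\xi$. The length scale $x_T$ is
of order $T^{1/2}(\log T)^{1/4}$.

\subsection{Discussion}

\subsubsection{Logarithmic superdiffusivity}

The study of superdiffusivity through the resolvent of the generator goes
back to \cite{LQSY04}, and is the method of \cite{QV13}. In two dimensions it
gave the exponent $2/3$ of the logarithm for asymmetric exclusion
\cite{Yau04}, and the exponent $1/2$ for the anisotropic KPZ equation
\cite{CET23}, in both cases up to diverging subleading factors. Cannizzaro,
Moulard and Toninelli \cite{CMT25} obtained the constant and the Gaussian
limit for the two-dimensional Burgers equation with quadratic current. For
diffusion in a critical two-dimensional random drift, Chatzigeorgiou, Morfe,
Otto and Wang \cite{CMOW22} and Armstrong, Bou-Rabee and Kuusi \cite{ABK24}
obtained sharp results by homogenising one scale at a time.

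Our theorems concern equation \eqref{e:spde}. We do not prove the
corresponding statements for lattice gases or for the Toom interface.

\subsubsection{Infrared asymptotic freedom}

Let $D_\ell$ be the diffusivity at time scale $e^\ell$, with $|g|=1$. We show
that, to leading order,
\begin{equation}\label{e:heur}
 D_{\ell+\delta}\approx D_\ell+\beta\delta/D_\ell .
\end{equation}
The dimensionless coupling $\alpha=D^{-2}$ therefore obeys
$\alpha\mapsto\alpha-2\beta\delta\alpha^2$, which has the form of the flow of
the $|\varphi|^6$ coupling in \cite{BLS20}. Its solution forgets the initial
condition, and this is why $\nu$ is absent from the limits. As in
\cite{BLS20}, the remaining variables decouple from this equation at leading
order. For us they describe the dependence of $D_\ell$ on momentum.

Separate upper and lower bounds do not determine the constant. The upper
bound at one scale uses the lower bound at the previous scale, and
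conversely, so the pair $(KD_\ell,D_\ell/K)$ reproduces itself for every $K$.
We avoid this by a recursion for the exact resolvent.

\subsubsection{Method of proof}

The RG map of \cite{BLS20} acts on Gaussian integrals and is not available
here. We replace it by a two-scale expansion, in the spirit of
\cite{CMOW22,ABK24}, carried out in the Wiener chaos formalism of
\cite{GP20,CET23}. The corrector in the expansion is the exact solution of
the resolvent equation, cut off slowly in the logarithm of its smallest
momentum. This part of the proof needs large $\nu/|g|$. We then reach all
couplings by analytic continuation in $\nu$. Analyticity of this kind is
familiar from the Stieltjes representation of effective diffusivities
\cite{AM91}.

\section{The RG map and RG flow}

By rescaling time and reflecting space, we may assume that $g=-1$. This
replaces $\nu$ by $\nu/|g|$. It also changes the condition $L\ge t^2$ by a
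constant factor, which is immaterial in the proofs.

\subsection{Chaos decomposition and the resolvent}

Let $\ip fh=\E\bar fh$, with norm $\|\cdot\|$. The operators
$a_k=\partial/\partial u_k$ and $a_k^*=u_k-a_{-k}$ obey
$[a_k,a_q^*]=\delta_{kq}$. The Wick monomials $a_{k_1}^*\cdots a_{k_n}^*1$
form an orthogonal basis. We regard such a monomial as a configuration of
\emph{particles} with momenta $k_i\in\K$. Its \emph{degree} is $N=n$, its
\emph{total momentum} is $\sum k_i$, and its \emph{energy} is $\sum k_i^2$,
the eigenvalue of $S=\sum_kk^2a_k^*a_k$. Inequalities between momenta always
refer to their absolute values. Let
\[
 b_q=L^{-1/2}\sum_{k_1+k_2=q}a_{k_1}a_{k_2},\qquad
 c_q=L^{-1}\sum_{k_1+k_2+k_3=q}a_{k_1}a_{k_2}a_{k_3}.
\]
The Fourier coefficients of the current are
$J_q=L^{-1/2}\int_0^L e^{-iqx}\wick{u(x)^3}\,dx=c_q^*1$. The generator is
$\Lc=-\nu S+A$ with $A=\sum_{k\in\K}ikJ_ka_k$. After we substitute
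$u_k=a_k^*+a_{-k}$ and symmetrise, the term with four annihilation operators
cancels, and $A=A_++A_0+A_-$ with
\begin{equation}\label{e:A}
 A_+=\sum_{k\in\K} ik\,c_k^*a_k,\qquad
 A_0=\frac{3i}2\sum_q q\,b_q^*b_q,\qquad
 A_-=\sum_{k\in\K}ik\,a_k^*c_k .
\end{equation}
Thus $A$ is antisymmetric on polynomials. It preserves the total momentum
and the parity of the degree.

We call each monomial in \eqref{e:A} a \emph{vertex}, its four momenta its
\emph{legs}, and the other particles \emph{spectators}. A \emph{part} of $A$
is an operator obtained by multiplying each matrix element of each vertex by
a number of modulus at most $1$. Let
$\|f\|_{1,\lambda}^2=\ip f{(\lambda+S)f}$. The next lemma is proved in
Appendix~\ref{app:vertex}. It is essential that the bound in (i) is linear in
$n$, and that $n$ does not multiply the logarithm.

\begin{lemma}\label{lem:vertex}
Let $A'$ be a part of $A$, let $f,f'$ be polynomials of degree at most
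$n\ge1$, and let $\kappa,\lambda>0$. The following hold with absolute
constants.
\begin{enumerate}
\item[(i)] If all legs of $A'$ are at most $\kappa$, then
\[
 |\ip{f'}{A'f}|\lesssim
 \big(n+\sqrt{\log_+(\kappa^2/\lambda)}\big)\|f'\|_{1,\lambda}\|f\|_{1,\lambda}.
\]
\item[(ii)] If $\kappa^2\le\lambda$ and every vertex of $A'$ has a leg at most
$\kappa$, then
\[
 |\ip{f'}{A'f}|\lesssim n^3\sqrt{1+\log_+\lambda^{-1}}\,
 (\kappa^2/\lambda)^{1/4}\|f'\|_{1,\lambda}\|f\|_{1,\lambda}.
\]
\item[(iii)] Suppose that $\kappa^2\le\lambda$, that all particles of $f$ have
momentum at most $\kappa$, and that $A'$ is a part of $A_++A_0$ in which every
vertex of $A_+$ creates a leg at most $\kappa$. Then
\[
 |\ip{f'}{A'f}|\lesssim n^3(\kappa^2/\lambda)^{1/4}\|f'\|_{1,\lambda}\|S^{1/2}f\|.
\]
\end{enumerate}
\end{lemma}

Given a \emph{mass} $\mu>0$, let $B=\mu-\Lc$, let $R=R_\mu=B^{-1}$ be the
resolvent of the process, and set
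\[
 \|f\|_+^2=\ip f{(\mu+\nu S)f},\qquad \|h\|_-^2=\ip h{(\mu+\nu S)^{-1}h}.
\]
The following standard facts are verified in Appendix~\ref{app:res}.

\begin{lemma}\label{lem:res}
Let $h,r$ be polynomials.
\begin{enumerate}
\item[(i)] We have $RBh=h$, and $BRh=h$ holds in each degree. Moreover,
\begin{equation}\label{e:energy}
 \|Rh\|_+^2=\Re\ip h{Rh},\qquad \|Rh\|_+\le\|h\|_-,\qquad
 |\ip h{Rr}|\le\|Rh\|_+\|r\|_- .
\end{equation}
\item[(ii)] For fixed $\mu$ and $L$, the map $\nu\mapsto Rh$ extends
analytically to $\Re\nu>0$, with $\|Rh\|\le\|h\|/\mu$ and $\Re\ip h{Rh}\ge0$.
\end{enumerate}
\end{lemma}

\subsection{Scales and the running diffusivity}

Until Section~\ref{sec:pf}, we assume that $\nu\ge\nu_0$ for a large absolute
constant $\nu_0$. A \emph{scale} is a real number $\ell\ge-\nu^2/2$. To it we
associate
\begin{equation}\label{e:param}
\begin{gathered}
 s=\nu^2+\ell,\qquad \sigma_\ell=(\nu^2+2\beta\ell_+)^{1/2},\qquad
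 \ell^-=\ell-3s^{4/5},\\
 M=\exp(s^{1/10}),\qquad m=\lceil s^{7/10}\rceil,\qquad
 \kappa_j=e^{-\ell/2}M^j .
\end{gathered}
\end{equation}
Thus $s$ is always large, and $\sigma_\ell\asymp\sqrt s$. Constants in
$\lesssim$ and $O(\cdot)$ do not depend on $\nu,\ell,L$. A factor is
\emph{negligible} if it is $O(s^CM^{-c})$ for some constants $c,C>0$.

A momentum is \emph{slow} at scale $\ell$ if it is at most $\kappa_{-1}$, and
a polynomial is slow if all its particles are. Let $\Q_\ell$ be the set of
slow momenta in $\K\cup\{0\}$; it decreases with $\ell$. By \eqref{e:param},
every momentum which is at most $\kappa_{m+1}$ is slow at scale $\ell^-$.

Let $F$ be the diagonal operator that multiplies a configuration of degree
$n$ and smallest momentum $k_{\min}$ by $\zeta(n)\theta(k_{\min})$. Here
\[
 \theta(x)=\frac1m\#\{1\le j\le m:x>\kappa_j\},
\]
and $\zeta$ equals $1$ up to $n_0=s^{3/5}$, equals $0$ beyond $2n_0$, and is
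linear in between. For $q\in\Q_\ell$, we define
\begin{equation}\label{e:defs}
 \chi_q=R_{e^{-\ell}}J_q,\qquad \psi_q=F\chi_q,\qquad
 D_\ell(q)=\nu+\ip{J_q}{\chi_q},\qquad d_\ell(q)=\nu+\ip{J_q}{\psi_q}.
\end{equation}
We call $\psi_q$ the \emph{corrector} and $D_\ell$ the \emph{running
diffusivity}. The corrector is a polynomial with total momentum $q$, and all
its particles have momentum above $\kappa_1$. It contains only odd degrees,
and these are at least $3$ because $q$ is slow. The number $D_\ell(0)$ is real.

We say that the scale $\ell$ is \emph{regular} if
\begin{equation}\label{e:reg}
 |D_\ell(q)-\sigma_\ell|\le\tfrac14\sigma_\ell,\qquad
 |d_\ell(q)-\sigma_\ell|\le\tfrac12\sigma_\ell\qquad(q\in\Q_\ell).
\end{equation}
For $\ell\le0$ we have $\|J_q\|_-\le\|J_q\|\lesssim1$. By \eqref{e:energy},
$D_\ell$ and $d_\ell$ are then $\nu+O(1)$, so all such scales are regular.

\subsection{RG map}

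The next proposition is the precise form of \eqref{e:heur}.

\begin{prop}\label{prop:step}
Let $\ell\ge0$, and suppose that all scales up to $\ell-1$ are regular.
\begin{enumerate}
\item[(i)] If the first bound of \eqref{e:reg} holds, then
$d_\ell(q)=D_\ell(q)+O(s^{2/5})$ for $q\in\Q_\ell$.
\item[(ii)] If $\ell$ is regular, $0\le\delta\le s^{14/15}$, and
$k\in\Q_{\ell+\delta}$, then
\[
 D_{\ell+\delta}(k)=D_\ell(k)+I(k)+O(s^{2/5}),\qquad
 I(k)=\frac6{L^2}\sum\frac1{e^{-\ell-\delta}+\sum_{i=1}^3d_\ell(k_i)k_i^2},
\]
where the sum is over $k_1,k_2,k_3\in\Q_\ell\setminus\{0\}$ with
$k_1+k_2+k_3=k$.
\end{enumerate}
\end{prop}

Iteration of this map gives the global flow.

\begin{theorem}\label{thm:flow}
Let $\nu\ge\nu_0$, $\ell\ge0$, and $L\ge\nu e^\ell$. All scales up to $\ell$
are regular, and
\[
 D_\ell(q)=\sigma_\ell+O(s^{7/15}),\qquad
 d_\ell(q)=\sigma_\ell+O(s^{7/15})\qquad(q\in\Q_\ell).
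\]
\end{theorem}

We prove Proposition~\ref{prop:step} in Section~\ref{sec:two}, and
Theorem~\ref{thm:flow} in Section~\ref{sec:flow}.

\section{The two-scale expansion}\label{sec:two}

In this section, slow polynomials have degree at most a fixed number
$\bar n$. Constants may depend on $\bar n$, and $s$ is large depending on
$\bar n$. For Proposition~\ref{prop:step} the choice $\bar n=25$ suffices, so
$\nu_0$ does not depend on $\bar n$.

\subsection{The corrector}

Let $\mathsf P$ be the projection onto configurations all of whose momenta
exceed $\kappa_0$.

\begin{lemma}\label{lem:corr}
Suppose that the first bound of \eqref{e:reg} holds. For $q\in\Q_\ell$ and
with mass $\mu=e^{-\ell}$,
\[
 \|\psi_q\|_+\lesssim s^{1/4},\qquad
 \mathsf P(\nu S-A)\psi_q=FJ_q+\rho_q,\qquad
 \|S^{-1/2}\rho_q\|\lesssim s^{3/20}.
\]
\end{lemma}

\begin{proof}
We write $\chi=\chi_q$, and $\chi^{(n)}$ for its component of degree $n$. By
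\eqref{e:energy}, $\|\chi\|_+^2=\Re D_\ell(q)-\nu\lesssim\sqrt s$, which gives
the first bound.

\smallskip\noindent\emph{Decay in the degree.}
Let $\tau_n=\|1_{N>n}\chi\|_+^2$. For odd $n\ge3$, we pair the equation
$B\chi=J_q$ with $1_{N\le n}\chi$. By antisymmetry and \eqref{e:energy}, this
gives $\tau_n=\Re\ip{\chi^{(n+2)}}{A_+\chi^{(n)}}$. For $n\ge\sqrt s$,
Lemma~\ref{lem:vertex}(i) with $\kappa=1$ and $\lambda=\mu/\nu$ then gives
\[
 \tau_{n+2}\le\tau_n\le\frac{Cn}\nu(\tau_{n-2}-\tau_{n+2}).
\]
Hence $\tau_{n+2}\le(1+\nu/(Cn))^{-1}\tau_{n-2}$. We iterate from $\sqrt s$ to
$n_0$, and use that $\nu$ is large, to obtain
\begin{equation}\label{e:tail}
 \|1_{N\ge n_0-2}\chi\|_+^2\lesssim(\sqrt s/n_0)^{c\nu}\|\chi\|_+^2
 \le s^{-1}\|\chi\|_+^2 .
\end{equation}

\smallskip\noindent\emph{The commutator.}
We have $B\psi_q=FJ_q+[F,A]\chi$, and we claim that
\begin{equation}\label{e:comm}
 \|(\mu+S)^{-1/2}[F,A]\chi\|\lesssim s^{-1/10}\|\chi\|_+ .
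\end{equation}
The commutator multiplies each matrix element of $A$ by the change in
$\zeta\theta$, and it involves only degrees up to $2n_0+2$. On these degrees,
the constant in Lemma~\ref{lem:vertex}(i), with $\kappa=1$ and $\lambda=\mu$,
is $O(n_0)$.

The change in $\zeta$ is at most $2/n_0$, and vanishes when the initial degree
is below $n_0-2$. Its contribution is bounded using \eqref{e:tail}.
Transitions that change $\theta$ by at most $1/m$ contribute
$O(n_0/m)\|\chi\|_+=O(s^{-1/10})\|\chi\|_+$.

In every other transition, there is $1\le j<m$ such that one of the two
configurations has a particle of momentum at most $\kappa_j$, while all
momenta of the other exceed $\kappa_{j+1}$. That particle must be a leg. If
there is a spectator, then both configurations have energy at least
$\kappa_{j+1}^2$. Lemma~\ref{lem:vertex}(ii), with $\kappa=\kappa_j$ and
$\lambda=\kappa_{j+1}^2$, then gives a negligible factor, even after summation
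over $j$. If there is no spectator, the transition is between degrees $1$ and
$3$, so $q$ is a leg. We then use Lemma~\ref{lem:vertex}(ii) with
$\kappa=\kappa_{-1}$ and $\lambda=\mu$. This proves \eqref{e:comm}.

Finally, $\rho_q=\mathsf P[F,A]\chi-\mu\psi_q$. We have $S\ge\mu$ on the first
term and $S\ge M^2\mu$ on the second, so the bound on $\rho_q$ follows from
\eqref{e:comm}.
\end{proof}

The next lemma shows that the corrector is almost unaffected by slow
spectators.

\begin{lemma}\label{lem:prod}
Suppose that the first bound of \eqref{e:reg} holds, and let
$\mu\le e^{-\ell}$. For slow polynomials $(y_q)_{q\in\Q_\ell}$, let
$\Phi=\sum_q\psi_qy_q$ and $Y^2=\sum_q\|y_q\|^2$. Then
$\|\Phi\|_+\lesssim s^{1/4}Y$, and
\begin{equation}\label{e:prod}
 B\Phi=\sum_q(FJ_q)y_q-\sum_{q\neq0}iq\,(d_\ell(q)-\nu)\,a_q^*y_q+r,
 \qquad \|r\|_-\lesssim s^{3/20}Y .
\end{equation}
\end{lemma}

\begin{proof}
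The modes above $\kappa_0$ are independent of the others, and we split
$S=S^{\rm hi}+S^{\rm lo}$ accordingly. The high modes of $\psi_qy_q$, and of
$\rho_qy_q$, have total momentum $q$. Terms with different $q$ are therefore
orthogonal, in any of our norms. On $\Phi$ we have
$S^{\rm hi}\ge\kappa_1^2$ and $S^{\rm lo}\le\bar n\kappa_{-1}^2$. This gives
the bound on $\|\Phi\|_+$, and shows that $\|(\mu+\nu S^{\rm lo})\Phi\|_-$ is a
negligible multiple of $Y$.

Let $A^{\rm hi}$ consist of the vertices whose legs all exceed $\kappa_0$, and
let $A^{\rm lo}=A-A^{\rm hi}$. Since $A^{\rm hi}\psi_q=\mathsf PA\psi_q$,
Lemma~\ref{lem:corr} gives
\[
 (\nu S^{\rm hi}-A^{\rm hi})\Phi=\sum_q(FJ_q)y_q+\sum_q\rho_qy_q .
\]
The last sum has norm $O(s^{3/20}Y)$, by orthogonality.

It remains to consider $A^{\rm lo}\Phi$. Its component with energy at least
$\kappa_1^2$ is negligible, by Lemma~\ref{lem:vertex}(ii) with
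$\kappa=\kappa_0$ and $\lambda=\kappa_1^2$. To reach a smaller energy, the
vertex must absorb every particle of $\psi_q$. There are at least three of
these, so the vertex belongs to $A_-$, and it acts on the component of
$\psi_q$ of degree $3$. The result is $iq\ip{J_q}{\psi_q}a_q^*y_q$, which
gives the second sum in \eqref{e:prod}.
\end{proof}

\subsection{Slow polynomials}

At a regular scale, the generator is effectively replaced on slow polynomials
by a diagonal operator. We define this operator, and a norm adapted to it, by
\[
 Z=\mu+\sum_{q\in\Q_\ell\setminus\{0\}}d_\ell(q)q^2a_q^*a_q,\qquad
 \|h\|_*^2=\ip h{(\mu+\sqrt s\,S)^{-1}h}.
\]
By \eqref{e:reg}, $\Re Z\gtrsim\mu+\sqrt s\,S$ on slow polynomials. Also,
$\|h\|_-\le s^{1/4}\|h\|_*$.

\begin{lemma}\label{lem:two}
Let $\ell$ be regular, and let
$\exp(-\ell-2s^{14/15})\le\mu\le e^{-\ell}$. For a slow polynomial $h$, let
$p=Z^{-1}h$ and $\Phi=\sum_qiq\,\psi_q\,a_qp$. Then
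\[
 B(p+\Phi)=h-h'+r,
\]
where $h'$ is slow at scale $\ell^-$, $\deg h'\le\deg h+2$, and
\[
 \|p\|_++\|\Phi\|_+\lesssim\|h\|_*,\qquad
 \|h'\|_*\lesssim s^{-1/30}\|h\|_*,\qquad
 \|r\|_-\lesssim s^{-1/10}\|h\|_* .
\]
The map $h\mapsto h'$ preserves total momentum and parity.
\end{lemma}

\begin{proof}
With $\lambda=\mu/\sqrt s$, we have
$\|p\|_{1,\lambda}\lesssim s^{-1/4}\|h\|_*$ and $\|p\|_+\lesssim\|h\|_*$. We
apply Lemma~\ref{lem:prod} with $y_q=iq\,a_qp$, for which
$Y=\|S^{1/2}p\|\lesssim s^{-1/4}\|h\|_*$. This gives the bound on $\Phi$. The
second sum in \eqref{e:prod} combines with $(\mu+\nu S)p$ to give $Zp=h$, so
\[
 B(p+\Phi)=h-A'p+r',\qquad A'p=Ap-\sum_qiq\,(FJ_q)\,a_qp,
\]
with $\|r'\|_-\lesssim s^{-1/10}\|h\|_*$. Here $A'$ is a part of $A$, in which
every vertex of $A_+$ creates a leg at most $\kappa_m$.

Let $h'$ be the component of $A'p$ in which all momenta are at most
$\kappa_{m+1}$. Since $\log(\kappa_{m+1}^2/\lambda)\lesssim s^{14/15}$,
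Lemma~\ref{lem:vertex}(i) gives
\[
 \|h'\|_*=s^{-1/4}\|(\lambda+S)^{-1/2}h'\|
 \lesssim s^{-1/4}s^{7/15}\|p\|_{1,\lambda}\lesssim s^{-1/30}\|h\|_* .
\]
The rest of $A'p$ has energy at least $\kappa_{m+1}^2$, and receives no
contribution from $A_-$. Its $\|\cdot\|_-$ norm is a negligible multiple of
$Y$, by Lemma~\ref{lem:vertex}(iii) with $\kappa=\kappa_m$ and with
$\kappa_{m+1}^2$ in place of $\lambda$. We include it in $r$.
\end{proof}

To apply this to the current, for $k\in\Q_\ell$ we write
\begin{equation}\label{e:Jsplit}
 (1-F)J_k=J^{\rm slow}+J^{\rm mid}+J^{\rm rest},
\end{equation}
according as the largest of the three momenta is at most $\kappa_{-1}$, lies
in $(\kappa_{-1},\kappa_{m+1}]$, or exceeds $\kappa_{m+1}$. Note that
$J^{\rm slow}$ is the entire slow component of $J_k$. There are $O(L^2K^2)$
triples with sum $k$ and largest momentum in $(K/2,K]$. Summation over dyadic
$K$ therefore gives
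\begin{equation}\label{e:Jbd}
 \|J^{\rm slow}\|_*^2\lesssim
 \frac{1+\log_+(\sqrt s\,\kappa_{-1}^2/\mu)}{\sqrt s},\qquad
 \|J^{\rm mid}\|_*^2\lesssim s^{3/10}.
\end{equation}
For $\mu$ as in Lemma~\ref{lem:two}, the first bound implies that
$\|J^{\rm slow}\|_*\lesssim s^{13/60}$. Each triple in $J^{\rm rest}$ has a
momentum at most $\kappa_m$, so
\begin{equation}\label{e:Jrest}
 \|J^{\rm rest}\|_-^2\lesssim L^{-2}\sum_{|k_1|\le\kappa_m}\sum_{k_2}
 \frac1{\kappa_{m+1}^2+k_2^2}\lesssim M^{-1}.
\end{equation}

\begin{lemma}\label{lem:iter}
Let $\ell_0=\ell$ and $\ell_{i+1}=\ell_i^-$, and suppose that
$\ell_0,\dots,\ell_{10}$ are regular scales. Let
$\exp(-\ell-\frac32s^{14/15})\le\mu\le e^{-\ell}$, and let $h$ be slow at scale
$\ell$, with $\deg h\le\bar n-20$. Then
\begin{equation}\label{e:iterA}
 \mu^{1/2}\|Rh-Z^{-1}h\|\lesssim s^{-1/30}\|h\|_* .
\end{equation}
If also $h$ is odd, with total momentum $k$ obeying $|k|\le\mu^{1/2}/M$, then
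with $X=\|RJ_k\|_+$,
\begin{equation}\label{e:iterB}
\begin{aligned}
 |\ip{J_k}{Z^{-1}h}|&\lesssim s^{13/60}\|h\|_*,\\
 |\ip{J_k}{Rh}-\ip{J_k}{Z^{-1}h}|&\lesssim(s^{11/60}+s^{-1/10}X)\|h\|_* .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Since $\ell-\ell_{11}\lesssim s^{4/5}$, the values of $s$ at these scales are
comparable, and $\mu$ is admissible in Lemma~\ref{lem:two} at each of them.
Starting from $h_0=h$, we apply that lemma to $h_i$ at scale $\ell_i$, which
produces $p_i,\Phi_i,r_i$ and $h_{i+1}=h_i'$. Then
$\|h_i\|_*\lesssim s^{-i/30}\|h\|_*$, and in particular
$\|h_{11}\|_-\lesssim s^{1/4-11/30}\|h\|_*\le s^{-1/10}\|h\|_*$. Hence
\begin{equation}\label{e:series}
 Rh=\sum_{i=0}^{10}(p_i+\Phi_i)+R\tilde r,\qquad
 \tilde r=h_{11}-\sum_{i=0}^{10}r_i,\qquad
 \|\tilde r\|_-\lesssim s^{-1/10}\|h\|_* .
\end{equation}
We have $\mu^{1/2}\|\cdot\|\le\|\cdot\|_+$. Also,
$\mu^{1/2}\|\Phi_0\|\le M^{-1}\|\Phi_0\|_+$, since $\Phi_0$ has energy at least
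$M^2\mu$. This proves \eqref{e:iterA}.

For \eqref{e:iterB}, we pair \eqref{e:series} with $J_k$. By \eqref{e:Jbd} at
scale $\ell_i$, $|\ip{J_k}{p_i}|\lesssim s^{13/60}\|h_i\|_*$. The remainder
contributes at most $X\|\tilde r\|_-$, by \eqref{e:energy}. Only the component
of $p_i$ of degree one, say $zu_k$, contributes to the degree-three component
of $\Phi_i$. Thus $\ip{J_k}{\Phi_i}=ikz(d_{\ell_i}(k)-\nu)$. Since
$\mu^{1/2}|z|\lesssim\|h_i\|_*$, this is a negligible multiple of $\|h\|_*$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

Let $\mu=e^{-\ell-\delta}$, with $\delta=0$ in case (i). Let
$k\in\Q_{\ell+\delta}$ and $X=\|RJ_k\|_+$. Then $|k|\le\mu^{1/2}/M$.

We apply Lemma~\ref{lem:prod} with $y_q=\delta_{qk}$. By \eqref{e:energy},
$|d_\ell(k)-\nu|\lesssim s$, so the second sum in \eqref{e:prod} has
$\|\cdot\|_-$ norm $O(s|k|\mu^{-1/2})$, which is negligible. Thus
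$B\psi_k=FJ_k+r$ with $\|r\|_-\lesssim s^{3/20}$, and
$RJ_k=\psi_k+R(1-F)J_k-Rr$. We pair this with $J_k$ and use
\eqref{e:energy}, \eqref{e:Jsplit} and \eqref{e:Jrest}, to get
\begin{equation}\label{e:pair}
 D_{\ell+\delta}(k)=d_\ell(k)+\ip{J_k}{RJ^{\rm slow}}
 +\ip{J_k}{RJ^{\rm mid}}+O(s^{3/20}X).
\end{equation}
The polynomial $J^{\rm mid}$ is slow at scale $\ell^-$. The scales needed to
apply Lemma~\ref{lem:iter} there all lie in $[-\nu^2/2,\ell-1]$. With
\eqref{e:Jbd}, that lemma gives
\begin{equation}\label{e:mid}
 |\ip{J_k}{RJ^{\rm mid}}|\lesssim(s^{13/60}+s^{-1/10}X)s^{3/20}
 \le s^{2/5}+s^{3/20}X .
\end{equation}

In case (i), \eqref{e:Jbd} gives $\|J^{\rm slow}\|_*\lesssim1$, so the same
argument shows that \eqref{e:mid} also holds for $J^{\rm slow}$. Since
$X^2=\Re D_\ell(k)-\nu\lesssim\sqrt s$, this proves (i).

In case (ii), we apply Lemma~\ref{lem:iter} to $J^{\rm slow}$ at scale $\ell$.
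By definition, $\ip{J_k}{Z^{-1}J^{\rm slow}}=I(k)$, so
$|I(k)|\lesssim s^{13/30}$ and
\[
 D_{\ell+\delta}(k)=d_\ell(k)+I(k)+O(s^{2/5}+s^{3/20}X).
\]
The real part of the left-hand side is $\nu+X^2$. Therefore
$X^2\lesssim\sqrt s+s^{3/20}X$, and $X\lesssim s^{1/4}$. With (i), this proves
(ii). \qed

\section{Analysis of the RG flow}\label{sec:flow}

\subsection{The perturbative term}

We have no estimate on the smoothness of $d_\ell(q)$ in $q$. None is needed,
because to first order its variation shifts $I(k)$ by the same amount for
all $k$.

\begin{lemma}\label{lem:I}
In the setting of Proposition~\ref{prop:step}(ii), suppose that
$L\ge\nu e^{\ell+\delta}$. Let $D=D_\ell(0)$ and
$\varepsilon=\max_{q\in\Q_\ell}|d_\ell(q)-D|$. There is a number $G$,
independent of $k$, such that
\[
 I(k)=\frac{\beta\delta}D+G+O(1+\varepsilon^2s^{-17/30}),\qquad
 |G|\lesssim\varepsilon s^{-1/15}.
\]
\end{lemma}

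\begin{proof}
Let $\mu=e^{-\ell-\delta}$, $e(q)=d_\ell(q)-D$, and $Q=k_1^2+k_2^2+k_3^2$. We
use $k_1,k_2$ as summation variables. By \eqref{e:reg} and the symmetry
between the three momenta,
\begin{equation}\label{e:Iexp}
 I(k)=\frac6{L^2}\sum\left(\frac1{\mu+DQ}
 -\frac{3e(k_1)k_1^2}{(\mu+DQ)^2}
 +\frac{O(\varepsilon^2/s)}{\mu+DQ}\right).
\end{equation}
As in \eqref{e:Jbd}, $L^{-2}\sum(\mu+DQ)^{-1}\lesssim s^{13/30}$. The second
and third terms are therefore $O(\varepsilon s^{-1/15})$ and
$O(\varepsilon^2s^{-17/30})$.

In the first two terms, we replace $k$ by $0$. Since $|k|\le\mu^{1/2}/M$, this
changes $\mu+DQ$ by a negligible relative amount, and it does not affect
$e(k_1)$. The range of summation changes only by points with
$Q\gtrsim\kappa_{-1}^2$, and by points on the lines $k_1+k_2\in\{0,k\}$. Each
of these sets contributes $O(1/D)$, for the lines because $L^2\mu\gtrsim D$.
We define $G$ to be the second term at $k=0$.

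For $k=0$, the set $\{Q\le\rho\}$ has area $\pi\rho/\sqrt3$ in the
$(k_1,k_2)$ plane. Since $L^2\mu\gtrsim D$, comparison with the integral shows
that the first term is
\[
 \frac6{(2\pi)^2}\frac\pi{\sqrt3}\,\frac{\log_+(D\kappa_{-1}^2/\mu)+O(1)}D
 =\frac{\beta\,(\delta+O(s^{1/10}))}D .
\]
This completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flow}}

Let $\eta(\ell)=\max_{q\in\Q_\ell}|D_\ell(q)-D_\ell(0)|$. Let $t_0=0$,
$s_j=\nu^2+t_j$, and $t_{j+1}=t_j+s_j^{14/15}$. We consider only scales
$\ell$ with $L\ge\nu e^\ell$. We prove by induction on $j$ that all scales up
to $t_j$ are regular, and that
\begin{equation}\label{e:IH}
 \eta(t_j)\le Ks_j^{7/15},\qquad
 |D_{t_j}(0)^2-\sigma_{t_j}^2|\le K^2s_j^{29/30}.
\end{equation}
Here $K$ is a large absolute constant, and $\nu_0$ is chosen after $K$, so
that $K^2s^{-1/30}$ is small at all scales. The case $j=0$ follows from
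$D_0=\nu+O(1)$.

Assume the statement for $j$, and write $s=s_j$ and $D=D_{t_j}(0)$. By
Proposition~\ref{prop:step}(i), we have $\varepsilon\le2Ks^{7/15}$ in
Lemma~\ref{lem:I}. Hence, for $0\le\delta\le s^{14/15}$ and
$k\in\Q_{t_j+\delta}$,
\[
 D_{t_j+\delta}(k)=D_{t_j}(k)+\frac{\beta\delta}D+G+O(s^{2/5}),\qquad
 |G|\lesssim Ks^{2/5},
\]
with constants independent of $K$. The terms $\beta\delta/D$ and $G$ cancel in
$D_{t_j+\delta}(k)-D_{t_j+\delta}(0)$. Therefore
\begin{equation}\label{e:inc}
 \eta(t_j+\delta)\le\eta(t_j)+O(s^{2/5}),\qquad
 D_{t_j+\delta}(0)^2=D^2+2\beta\delta+O(Ks^{9/10}).
\end{equation}
Since $s_{j+1}^{7/15}-s_j^{7/15}\ge\frac13s^{2/5}$ and
$s_{j+1}^{29/30}-s_j^{29/30}\ge\frac12s^{9/10}$, this advances \eqref{e:IH}
when $K$ is large.

It also follows from \eqref{e:IH}--\eqref{e:inc} that
$|D_\ell(q)-\sigma_\ell|\lesssim K^2s^{7/15}$ for all
$\ell\in[t_j,t_{j+1}]$ and $q\in\Q_\ell$. This gives the first bound of
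\eqref{e:reg} on the whole interval. We then apply
Proposition~\ref{prop:step}(i) on successive intervals of length one. It gives
the same estimate for $d_\ell(q)$, and hence the regularity of all scales up
to $t_{j+1}$. \qed

\section{Proof of Theorems~\ref{thm:D}--\ref{thm:clt}}\label{sec:pf}

\subsection{Proof of Theorem~\ref{thm:D}}

Consider any sequence with $\mu\to0$ and $L\ge\mu^{-3/2}$, and let
\[
 H_\mu(\nu)=\frac{\ip{J_0}{R_\mu J_0}}{\sqrt{2\beta\log\mu^{-1}}}.
\]
By Theorem~\ref{thm:flow}, $H_\mu(\nu)\to1$ for each real $\nu\ge\nu_0$. By
Lemma~\ref{lem:res}(ii), the $H_\mu$ are analytic on $\Re\nu>0$ with
nonnegative real part. Since they are bounded at $\nu_0$, they form a normal
family. By Vitali's theorem,
\begin{equation}\label{e:allnu}
 H_\mu(\nu)\to1\qquad\text{for every }\nu>0 .
\end{equation}

It remains to pass from Laplace transforms to fixed times. Fix $\nu>0$, and
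let $\mathfrak m$ be the even spectral measure of the stationary real process
$J_0(u(t))$. By \eqref{e:GK}--\eqref{e:tune},
\[
 \ip{J_0}{R_\mu J_0}=\int\frac{\mu}{\mu^2+\omega^2}\,\mathfrak m(d\omega),
 \qquad
 \mathsf D_L(t)-\nu=\int\frac{1-\cos\omega t}{t\omega^2}\,\mathfrak m(d\omega).
\]
Let $\mathfrak m_t$ be the image of $t\mathfrak m/\mathsf D_*(t)$ under
$x=\omega t$. By \eqref{e:allnu} with $\mu=y/t$,
\[
 \int\frac y{y^2+x^2}\,\mathfrak m_t(dx)\to1\qquad(y>0).
\]
In particular, the measures $\mathfrak m_t(dx)/(1+x^2)$ have bounded mass. A
limit point on $\R\cup\{\infty\}$ consists of an even measure
$\mathfrak m_\infty(dx)/(1+x^2)$ on $\R$ and an atom $z$ at infinity, with
\[
 \int\frac y{y^2+x^2}\,\mathfrak m_\infty(dx)+zy=1\qquad(y>0).
\]
We let $y\to\infty$ to see that $z=0$. By uniqueness of the Stieltjes
transform, $\mathfrak m_\infty=dx/\pi$. Thus the convergence is weak
convergence on $\R$, and we may integrate the bounded continuous function
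$(1+x^2)(1-\cos x)/x^2$. This gives
\[
 \frac{\mathsf D_L(t)-\nu}{\mathsf D_*(t)}\to
 \int_\R\frac{1-\cos x}{\pi x^2}\,dx=1 . \qed
\]

\subsection{Proof of Theorem~\ref{thm:clt}}

Let $\mu=1/T$ and $\sigma=x_T^2/T$; we use only that
$\sigma\sim(2\beta\log T)^{1/2}$. Fix $n$ and $K$. Let $V$ be the space of
polynomials of degree at most $n$ in the modes $|k|\le K/x_T$. Let
$\mathcal R=\mu R_\mu$ and $\mathcal R_0=\mu(\mu+\sigma S)^{-1}$. We claim that,
for every $\nu>0$,
\begin{equation}\label{e:resconv}
 \epsilon_T=\sup_{h\in V,\,\|h\|\le1}\|(\mathcal R-\mathcal R_0)h\|\to0 .
\end{equation}
For $\nu\ge\nu_0$, take $\ell=\log T-\sqrt{\log T}$. The elements of $V$ are
then slow, and $d_\ell=(1+o(1))\sigma$ uniformly on $\Q_\ell$, by
Theorem~\ref{thm:flow}. Since $\mu^{1/2}\|h\|_*\le\|h\|$, the claim follows
from \eqref{e:iterA}. For general $\nu$, choose unit vectors $h_T\in V$ and
$f_T$ which attain the supremum at that $\nu$. As functions of $\nu$, the
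numbers $\ip{f_T}{(\mathcal R-\mathcal R_0)h_T}$ are analytic and bounded by
$2$ on $\Re\nu>0$, and they tend to zero on $[\nu_0,\infty)$. Vitali's theorem
gives \eqref{e:resconv}.

We now use the usual Trotter--Kato argument. Let $P_t=e^{tT\Lc}$ and
$P_t^0=e^{-tT\sigma S}$. The space $V$ is invariant under $S$, and for $h\in V$,
\[
 \frac d{dr}P_{t-r}\mathcal R\mathcal R_0P_r^0h
 =P_{t-r}(\mathcal R_0-\mathcal R)P_r^0h .
\]
We integrate over $[0,t]$, and replace $\mathcal R$ by $\mathcal R_0$ in the
two boundary terms, to obtain
$\|(P_t-P_t^0)\mathcal R_0^2h\|\le(t+2)\epsilon_T\|h\|$. On $V$ we have
$\mathcal R_0^{-1}\le1+nK^2$. Hence $\|(P_t-P_t^0)h\|\to0$, uniformly over
unit vectors $h\in V$.

Consider a mixed moment of variables $u^T(t_i,\varphi_i)$, where the
$\hat\varphi_i$ have compact support. We write it using the Markov property,
and replace each $P_t$ by $P_t^0$, beginning with the latest time. At each
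step the semigroup acts on an element of $V$, for suitable $n$ and $K$, whose
norm is bounded by Gaussian hypercontractivity. By stationarity and H\"older's
inequality, each replacement has error $o(1)$. The moment is therefore
asymptotic to that of the Gaussian process with semigroup $P^0_t$. Since
$L/x_T\to\infty$, the covariance of this process is a Riemann sum which
converges to the covariance of $w$. The method of moments proves the theorem
for these test functions. General Schwartz functions follow by approximation,
since $\limsup_T\E\,u^T(t,\varphi)^2\le\|\varphi\|_2^2$. \qed

\appendix

\section{Vertex estimates}\label{app:vertex}

We prove Lemma~\ref{lem:vertex}. Since $A$ changes the degree by at most two,
it suffices to consider homogeneous $f$ and $f'$. We represent them by
symmetric kernels, normalised so that
$\|f\|^2=\sum_{\mathbf k}|f(\mathbf k)|^2$. The matrix elements of $a_k$ and
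$a_k^*$ are nonnegative, and our norms depend only on the absolute values of
the kernels. We may therefore assume that $f,f'\ge0$, and bound
$|\ip{f'}{A'f}|$ by a multiple of
\begin{equation}\label{e:abs}
 \sum_k|k|\ip{c_kf'}{a_kf}+\sum_q|q|\ip{b_qf'}{b_qf}
 +\sum_k|k|\ip{a_kf'}{c_kf},
\end{equation}
with the legs restricted as in the hypotheses.

Let $f$ have degree $n$. For any positive weight $W$, which may depend on the
whole configuration $\mathbf k$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:CS}
 \sum_k\|c_kf\|^2\le
 \sup\Big(L^{-2}\!\!\sum_{k_1+k_2+k_3=k}\!\!W^{-1}\Big)
 \sum_{\mathbf k}f(\mathbf k)^2\sum_{i,j,l}W(k_i,k_j,k_l;\mathbf k).
\end{equation}
The supremum is over $k$ and the spectators, and the last sum is over distinct
indices. The same holds with the range of the triple restricted, and there is
a similar inequality for $b_q$.

\smallskip\noindent\emph{Proof of (i).}
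We claim that, when the three momenta in $c_k$ are at most $\kappa$,
\begin{equation}\label{e:cbd}
 \sum_k\|c_kf\|^2\lesssim(n^2+\log_+(\kappa^2/\lambda))\|f\|_{1,\lambda}^2 .
\end{equation}
Let $[k]=(k^2+\lambda/n)^{1/2}$. For a configuration $\mathbf k$ and $K>0$, let
\[
 \omega_{\mathbf k}(K)=\sum_{j:[k_j]\le K}([k_j]/K)^{1/2}.
\]
By symmetry, we may restrict the triple to $[k_1]\ge[k_2],[k_3]$. We take
\[
 W=\frac{[k_1][k_2]^{1/2}[k_3]^{1/2}}{\omega_{\mathbf k}([k_1])^2}.
\]
Then $\sum_{i,j,l}W\le\sum_i[k_i]^2=\lambda+\sum_ik_i^2$. Let $\mathbf k'$ be
the configuration of spectators. If $[k_1]\in(K/2,K]$, then
$\omega_{\mathbf k}([k_1])\le3+\sqrt2\,\omega_{\mathbf k'}(K)$. Also,
$L^{-1}\sum_{0<|k|\le K}|k|^{-1/2}\lesssim K^{1/2}$. These triples therefore
contribute $O(1+\omega_{\mathbf k'}(K)^2)$ to the first factor in
\eqref{e:CS}. There are $O(1+\log_+(n\kappa^2/\lambda))$ dyadic values of $K$.
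Since $\omega_{\mathbf k'}(K)\le n$ and
$\sum_K\omega_{\mathbf k'}(K)\lesssim n$, this proves \eqref{e:cbd}.

For $b_q$ with $q\ne0$, we take $W=k_1^2+k_2^2$. Then
$L^{-1}\sum_{k_1+k_2=q}W^{-1}\lesssim|q|^{-1}$, so
\begin{equation}\label{e:bbd}
 \sum_q|q|\,\|b_qf\|^2\lesssim n\|S^{1/2}f\|^2 .
\end{equation}
Since $\sum_kk^2\|a_kf\|^2=\|S^{1/2}f\|^2$, the Cauchy--Schwarz inequality in
\eqref{e:abs} gives (i).

\smallskip\noindent\emph{Proof of (ii) and (iii).}
Let $\tilde c_k$ and $\tilde b_q$ be $c_k$ and $b_q$ with the first momentum
restricted to be at most $\kappa$. We take $W$ to be $\lambda$ plus the sum of
the squares of the annihilated momenta. Then
\[
 L^{-2}\sum_{|k_1|\le\kappa}\sum_{k_2}\frac1{\lambda+k_2^2},\qquad
 L^{-1}\sum_{|k_1|\le\kappa}\frac{|q|}{\lambda+q^2/2},\qquad
 L^{-1}\sum_{k_1}\frac{\kappa}{\lambda+k_1^2}
\]
are all $O(\kappa/\sqrt\lambda)$. Also,
$\sum_{|k|\le\kappa}k^2\|a_kf\|^2\le n\kappa^2\|f\|^2$. Hence, for
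$\kappa^2\le\lambda$,
\begin{equation}\label{e:soft}
 \sum_k\|\tilde c_kf\|^2+\sum_q|q|\,\|\tilde b_qf\|^2
 +\sum_{|q|\le2\kappa}|q|\,\|b_qf\|^2+\sum_{|k|\le\kappa}k^2\|a_kf\|^2
 \lesssim n^3\frac\kappa{\sqrt\lambda}\|f\|_{1,\lambda}^2 .
\end{equation}
For (ii), we apply \eqref{e:soft} in \eqref{e:abs} to the factor containing the
small leg. To the other factor we apply the bounds from the proof of (i), with
$\kappa=1$. For (iii), the factor containing $f'$ is either $\tilde c_kf'$, or
$b_qf'$ with $|q|\le2\kappa$. We apply \eqref{e:soft} to it, and the factor
containing $f$ contributes $O(\sqrt n)\|S^{1/2}f\|$. \qed

\section{The resolvent}\label{app:res}

We verify Lemma~\ref{lem:res}; see \cite{KLO12} for background. The vector
field $(ikJ_k)_{k\in\K}$ is divergence-free, and it is tangent to spheres
because $\int u\,\partial_x\wick{u^3}\,dx=0$. The process is therefore
non-explosive, has finite moments, and preserves the Gaussian measure. Its
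time reversal is obtained by replacing $A$ by $-A$. By It\^o's formula,
polynomials lie in the domains of both generators. This gives $RBh=h$, and by
duality it gives $BRh=h$ in each degree.

The noise is nondegenerate, so $f=Rh$ is smooth. The martingale
$f(u(t))-f(u(0))-\int_0^t\Lc f(u(r))\,dr$ has variance $-2t\Re\ip f{\Lc f}$. By
It\^o's formula, the variance is also $2t\nu\|S^{1/2}f\|^2$. This proves the
identity in \eqref{e:energy}, and the second statement follows from it. The
identity also holds for the reversed process, so
$\|R^*h\|_+^2=\Re\ip h{Rh}=\|Rh\|_+^2$. This gives the third statement.

For (ii), let $\Pi_n=1_{N\le n}$, with $n\ge\deg h$. For $\Re\nu>0$, let $f_n$
solve the finite-dimensional equation $\Pi_n(\mu+\nu S-A)\Pi_nf_n=h$. It is
analytic in $\nu$, and
\[
 \mu\|f_n\|^2+\Re\nu\,\|S^{1/2}f_n\|^2=\Re\ip h{f_n}.
\]
For real $\nu$, any weak limit point $f$ of $(f_n)$ has $\|f\|_+<\infty$ and
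solves $Bf=h$ in each degree. Let $z=f-Rh$. We pair $Bz=0$ with $\Pi_nz$ and
use Lemma~\ref{lem:vertex}(i), to get
\[
 \|\Pi_nz\|_+^2\le C_{\mu,\nu}\,n\,\|1_{n-1\le N\le n+2}\,z\|_+^2 .
\]
Since $\|z\|_+<\infty$ and $\sum1/n=\infty$, the right-hand side tends to zero
along a subsequence, so $z=0$. Thus $f_n\to Rh$ weakly for all $\nu>0$. By
Vitali's theorem, $f_n$ converges weakly on $\Re\nu>0$ to an analytic function.
The limit inherits the bounds $\|f_n\|\le\|h\|/\mu$ and $\Re\ip h{f_n}\ge0$.
\qed

\begin{thebibliography}{99}

\bibitem{ABK24}
S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi.
Superdiffusive central limit theorem for a Brownian particle in a
critically-correlated incompressible random drift. arXiv:2404.01115.

\bibitem{AM91}
M.~Avellaneda and A.J.~Majda.
An integral representation and bounds on the effective diffusivity in passive
advection by laminar and turbulent flows.
\emph{Commun. Math. Phys.} {\bf 138} (1991).

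\bibitem{BLS20}
R.~Bauerschmidt, M.~Lohmann, and G.~Slade.
Three-dimensional tricritical spins and polymers.
\emph{J. Math. Phys.} {\bf 61} (2020).

\bibitem{BPB94}
P.-M.~Binder, M.~Paczuski, and M.~Barma.
Scaling of fluctuations in one-dimensional interface and hopping models.
\emph{Phys. Rev. E} {\bf 49} (1994).

\bibitem{CET23}
G.~Cannizzaro, D.~Erhard, and F.~Toninelli.
The stationary AKPZ equation: logarithmic superdiffusivity.
\emph{Commun. Pure Appl. Math.} {\bf 76} (2023).

\bibitem{CMT25}
G.~Cannizz, Q.~Moulard, and F.~Toninelli.
Superdiffusive central limit theorem for the stochastic Burgers equation at
the critical dimension. arXiv:2501.00344.

\bibitem{CMOW22}
G.~Chatzigeorgiou, P.~Morfe, F.~Otto, and L.~Wang.
The Gaussian free-field as a stream function: asymptotics of effective
diffusivity in infra-red cut-off. arXiv:2212.14244.

\bibitem{DLSS91}
B.~Derrida, J.L.~Lebowitz, E.R.~Speer, and H.~Spohn.
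Fluctuations of a stationary nonequilibrium interface.
\emph{Phys. Rev. Lett.} {\bf 67} (1991).

\bibitem{DS92}
P.~Devillard and H.~Spohn.
Universality class of interface growth with reflection symmetry.
\emph{J. Stat. Phys.} {\bf 66} (1992).

\bibitem{GP20}
M.~Gubinelli and N.~Perkowski.
The infinitesimal generator of the stochastic Burgers equation.
\emph{Probab. Theory Related Fields} {\bf 178} (2020).

\bibitem{KLO12}
T.~Komorowski, C.~Landim, and S.~Olla.
\emph{Fluctuations in Markov Processes}. Springer (2012).

\bibitem{LQSY04}
C.~Landim, J.~Quastel, M.~Salmhofer, and H.-T.~Yau.
Superdiffusivity of asymmetric exclusion process in dimensions one and two.
\emph{Commun. Math. Phys.} {\bf 244} (2004).

\bibitem{PBMH92}
M.~Paczuski, M.~Barma, S.N.~Majumdar, and T.~Hwa.
Fluctuations of a nonequilibrium interface.
\emph{Phys. Rev. Lett.} {\bf 69} (1992).

\bibitem{QV13}
J.~Quastel and B.~Valk\'o.
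Diffusivity of lattice gases.
\emph{Arch. Ration. Mech. Anal.} {\bf 210} (2013).

\bibitem{Yau04}
H.-T.~Yau.
$(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion
process. \emph{Ann. of Math.} {\bf 159} (2004).

\end{thebibliography}

\end{document}
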